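# All-Pairs Max-Flow in $O(n^{3.626})$ Time on Directed Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that computes a minimum $s$-$t$ cut, and hence the maximum flow value, for all pairs of vertices of an $n$-vertex directed graph with polynomially bounded integer capacities. It runs in $n^{2+\omega(1,1,2)/2+o(1)}=O(n^{3.626})$ time. On dense graphs the best published bound is $n^{4+o(1)}$, obtained by one max-flow computation per pair, and beating it was posed as an open problem in [Trabelsi 2023, 2026]. Our bound also holds for vertex capacities. For a single source the running time is $n^{(3+\omega)/2+o(1)}=O(n^{2.686})$.

We build on the bipartite matching algorithm of [v.d.Brand et al. 2020], which runs a continuous method on a sample of the edges and uses expanders to find the edges that matter by watching only the vertices. We develop this into a minimum cut algorithm that reaches the graph only through $n^{1+o(1)}$ operations on slowly changing vertex sets. Fast matrix multiplication then serves these operations for all pairs together.

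## 1 Introduction

In the *all-pairs max-flow* problem we are given a capacitated graph with $n$ vertices and $m$ edges, and must output the value of a maximum $s$-$t$ flow for every pair $(s,t)$. For undirected graphs with edge capacities, $n-1$ flow computations suffice [GH61], and the whole problem can be solved in almost-linear time [ALPS23].

Directed graphs and vertex-capacitated graphs have no Gomory–Hu tree. There the baseline is to run an almost-linear time max-flow algorithm [CKL+22] once per pair, which costs $n^{4+o(1)}$ on dense graphs. Algebraic methods do better for unit capacities when the graph is sparse [CLL13] or when only small flow values are wanted [AJ23].

The known lower bounds leave room for improvement. The Strong Exponential Time Hypothesis gives a bound of $n^{3-o(1)}$ [KT18]. The problem is also at least as hard as detecting a 4-clique [AGI+19, HLSW23], so a subquartic algorithm is expected to need fast matrix multiplication. Trabelsi showed that matrix multiplication does help to *verify* a proposed answer, first for vertex capacities and unit edge capacities [Tra23] and recently for general capacities [Tra26]. Both papers ask whether the answer can be *computed* in $O(n^{4-\varepsilon})$ time.

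### 1.1 Our Results

We answer this question affirmatively. The algorithm handles any large batch of minimum cut problems on nearly the same graph. Let $\mathrm{MM}(n,k)\ge n(n+k)$ be the time to multiply an $n\times n$ matrix by an $n\times k$ matrix with $O(\log n)$-bit integer entries.

**Theorem 1.1.** *Let $G$ be an $n$-vertex directed graph with integer capacities in $[0,W]$, where $W\le n^{O(1)}$. Suppose we are given $k\le n^{O(1)}$ instances. Each consists of terminals $s\neq t$ and a list of $O(n)$ arcs whose capacities are replaced by other integers in $[0,W]$. With high probability, we can compute a minimum $s$-$t$ cut and its value for every instance in total time*
$$n^{1+o(1)}\sqrt{k\cdot \mathrm{MM}(n,k)}.$$

We have $\mathrm{MM}(n,n)=n^{\omega+o(1)}$ with $\omega<2.3714$ [ADV+25], and $\mathrm{MM}(n,n^2)=n^{\omega(1,1,2)+o(1)}$ with $\omega(1,1,2)<3.2517$ [LU18]. This gives the following results (see Section 7.2).

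1. All-pairs max-flow in directed graphs takes $O(n^{3.626})$ time.
2. The same bound holds with vertex capacities, in directed or undirected graphs. In particular it holds for all-pairs vertex connectivity.
3. The max-flow values from one source to all sinks take $O(n^{2.686})$ time.
4. The $s$-$t$ max-flow values after each possible single vertex failure take $O(n^{2.686})$ time.

The recently announced bound $\omega\le 9/4$ [Ope26] lowers these exponents to $3.625+o(1)$ and $2.625+o(1)$. If $\omega=2$, our all-pairs bound is $n^{3.5+o(1)}$. This equals the time that the deterministic verifier of [Tra26] needs to check a certificate under the same assumption.

| Year | Reference | Restriction | Time |
|---|---|---|---|
| 2011 | [CLL13] | unit capacities | $m^{\omega+o(1)}$ |
| 2022 | [CKL+22], once per pair | none | $n^2m^{1+o(1)}$ |
| 2023 | [AJ23] | unit capacities, values up to $\kappa$ | $(\kappa n)^{\omega+o(1)}$ |
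| 2026 | **This paper** | none | $O(n^{3.626})$ |

*Table 1: Algorithms for all-pairs max-flow in directed graphs with polynomially bounded integer capacities.*

The algorithm outputs cuts and values, not flows. We do not know whether the 4-clique time $n^{\omega(1,1,2)+o(1)}$ can be reached.

### 1.2 Techniques

Van den Brand, Lee, Nanongkai, Peng, Saranurak, Sidford, Song and Wang [BLN+20] make the iterations of an interior point method (IPM) sublinear with two ideas. First, a step can be taken on a random sample of the edges. Second, an edge can have a large potential difference only if one of its ends is far from the center of its cluster, and in an expander there are few such vertices. Their heavy hitter data structure therefore watches vertices instead of edges.

That algorithm still reads every edge, which we cannot afford to do once per pair. We build the clusters from samples alone, and we keep the total movement of vertices relative to their centers at $n^{1+o(1)}$.

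We also borrow the following ingredients.

- We minimize sampled objectives with the dual $\ell_1$-IPM approach and the min-ratio cut data structure of [BCK+24].
- To keep the minimizer from overfitting the sample, we add a random linear term. This is objective perturbation from differential privacy [CMS11], used for generalization in the spirit of [DFH+15].
- Our geometrically distributed offsets resemble the random shifts of [MPX13], and our refinement of clusters resembles Clarkson's sampling method [Cla95].
- Balancing matrix products against direct scanning goes back at least to Matoušek's dominance product [Mat91]. Evaluating many cuts by one matrix product appears in [Tra23].

### 1.3 Organization

Sections 2 and 3 contain preliminaries and an overview. Section 4 reduces minimum cut to minimizing $O(\log n)$ sampled convex functions. Section 5 gives the data structure through which we access the graph, and Section 6 uses it to minimize the sampled functions. Section 7 proves Theorem 1.1 and its consequences.

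## 2 Preliminaries

We write $a_+=\max(a,0)$ and use $\tilde O(\cdot)$ to hide $\operatorname{polylog} n$ factors. We assume that $n$ is sufficiently large. A quantity is *negligible* if it is smaller than every inverse polynomial in $n$.

**Parameters.** With logarithms to base 2, let
$$M=n^2W,\qquad Z=2^{\lceil\log^{1/3}n\rceil},\qquad R=2^{\lceil\log^{2/3}n\rceil},\qquad L=1+\Big\lceil\frac{2\log M}{\log R}\Big\rceil,\qquad T=nR^3Z^{8L+1}.$$
Thus $Z$ exceeds every fixed power of $\log n$, and $R$ exceeds every fixed power of $Z$. Since $L=O(\log^{1/3}n)$, we have $T=n^{1+o(1)}$ and $2^{L^2}=n^{o(1)}$.

**Cuts and potentials.** Fix one instance, with capacities $c_{uv}$. Let $S^*\ni s$ be a minimum cut, $\mathrm{OPT}$ its value, and $y^*$ its indicator vector. Define
$$f(x)=\sum_{u,v}c_{uv}(x_u-x_v)_+,\qquad \mathcal X=\{x\in\mathbb R^V: x_s=1,\ x_t=0\}.$$
The value $f(x)$ is the integral over $\tau$ of the capacity leaving $\{v:x_v>\tau\}$. Hence $f\ge\mathrm{OPT}$ on $\mathcal X$. Moreover, if $x\in\mathcal X$ and $f(x)<\mathrm{OPT}+1$, then some threshold $\tau\in[0,1)$ gives a minimum cut.

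Given a current point $y$, let $\prec$ order the vertices by increasing $y$, with ties broken by index. For a pair $e=\{u,v\}$ with $u\prec v$, put $z_e(x)=x_u-x_v$ and $w_e=c_{uv}+c_{vu}$. Then $z_e(y)\le0$ and $\sum_e w_e\le M$, and
$$f(x)=\langle g,x\rangle+\sum_e w_e\,z_e(x)_+,\qquad\text{where } g_v=\sum_{u\prec v}c_{vu}-\sum_{u\succ v}c_{uv}.\tag{1}$$
In particular, the values of the threshold cuts of $y$ are suffix sums of $g$.

A pair is *inverted* at $y$ if it consists of $u\in S^*$ and $v\notin S^*$ with $y_u\le y_v$. Let $\mathrm{Inv}(y)$ be the total weight $w_e$ of the inverted pairs.

**Lemma 2.1.** *For $y\in\mathcal X$ we have $\sum_{e\text{ inverted}}w_e|z_e(y)|\le f(y)-\mathrm{OPT}$.*

*Proof.* For large $\tau$, a pair-by-pair computation gives
$$f(y+\tau y^*)=f(y)+\tau f(y^*)-\sum_{e\text{ inverted}}w_e|z_e(y)|.$$
The left side is at least $(1+\tau)\mathrm{OPT}$, because $(y+\tau y^*)/(1+\tau)\in\mathcal X$. ∎

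**Poisson variables.** If $X$ is Poisson with mean $\mu$, then $\mathbb E[X\psi(X)]=\mu\,\mathbb E[\psi(X+1)]$ for every $\psi\ge0$. Markov's inequality applied to $e^{\pm X}$ shows that, with probability at least $1-2e^{-\tau}$,
$$X\le2\mu+\tau\quad\text{and}\quad \mu\le 2X+2\tau.\tag{2}$$

**Expanders.** For a partition $P$ of $V$ into *clusters*, define the seminorm
$$\|x\|_P=\sum_{C\in P}\min_{p\in\mathbb R}\sum_{v\in C}|x_v-p|.$$

**Lemma 2.2** (from [SW19])**.** *Given a multigraph $H$ on $V$ with $m$ edges and $\phi\in(0,1)$, we can w.h.p. find in $\tilde O(n+m/\phi)$ time a partition $P$ with $\tilde O(\phi m)$ edges between clusters, such that for all $x$,*
$$\|x\|_P\le\phi^{-1}\sum_{uv\in H}|x_u-x_v|.$$

*Proof.* The algorithm of [SW19] has these time and edge bounds, and its clusters have conductance at least $\phi$. We make isolated vertices singletons. Then every subset $S$ of a cluster $C$ has at least $\phi\min(|S|,|C\setminus S|)$ edges to $C\setminus S$. Integrate this over the threshold sets of $x$, taking $p$ to be a median of $x$ on $C$. ∎

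**Min-ratio cuts.** We use the following data structure as a black box.

**Lemma 2.3** ([BCK+24, Definition 5.2 and Theorem 5.4])**.** *There are $K=n^{o(1)}$ and a deterministic data structure with the following guarantees. It stores a connected undirected multigraph with at most $n^2$ edges and capacities $u_a\in[n^{-O(1)},n^{O(1)}]$. It also stores a polynomially bounded vertex gradient $\bar g$ with sum zero, a potential vector $x$, and a step length $\eta$.*

- *It supports inserting and deleting an edge, moving gradient between two vertices, and reading an entry of $x$.*
- *After each update it holds a set $C$ and an upper bound $\bar c$ on the capacity of the cut $C$. It returns the ratio $\bar g(C)/\bar c$, which satisfies*
$$\frac{\bar g(C)}{\bar c}\le\frac1K\min_{\Delta\text{ nonconstant}}\frac{\langle\bar g,\Delta\rangle}{\sum_{a=vv'}u_a|\Delta_v-\Delta_{v'}|}.$$
- *The operation* Toggle *adds $(\eta/\bar c)\mathbf 1_C$ to $x$. It reports a set of edges containing every $a=vv'$ for which $u_a(x_v-x_{v'})$ has changed by at least $\eta$ since $a$ was inserted or last reported.*

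*Initialization takes time $K$ per edge, and each operation takes amortized time $K$. The total number of reported edges is at most $K$ times the number of toggles.*

The cited statement has $\eta=1$, and the general case follows by rescaling. We assume $K\ge Z$.

**Arithmetic.** We describe the algorithm over the reals, but polylogarithmic precision suffices. Each outer iterate may be rounded to an inverse polynomial grid (see $\zeta$ in Section 4.2). The sampled functions are $n^{-O(1)}$-strongly convex, and the method of Section 6 tolerates inverse polynomial errors in its derivatives. All matrix products and cut values are exact.

## 3 Overview

### 3.1 Sharing Work Between Instances

If $n^2$ instances each multiply the same matrix by one vector, the cost per instance is $O(n^{1.252})$. Suppose that an instance has a slowly changing set $X$ and wants the total weight between a vertex and $X$. It can store the product for an old copy of $X$ and correct directly for the last $q$ changes. This costs about $q+n^{1.252}/q$ per operation, which is $n^{0.626}$ for the best $q$.

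We therefore want a minimum cut algorithm that makes only $n^{1+o(1)}$ such operations. A method that touches every vertex in each of $\sqrt n$ iterations would make too many.

### 3.2 Covers

By (1), a pair needs attention only when its two potentials are about to cross. We assign to every pair a cluster containing it and a radius. A vertex is examined only when it has moved, relative to the center of a cluster, by an $n^{-o(1)}$ fraction of that cluster's radius. We call such a system of clusters a *cover*.

The radii must meet two opposing requirements. They must be small, so that smoothing $f$ at their scale costs less than the current optimality gap. They must also be large, so that reaching $y^*$ takes a total movement of only $n^{1+o(1)}$ radii.

Smoothing itself lets us meet both. At the minimizer of a smoothed objective, $S^*$ separates little of the weight on pairs with nearly equal potentials. So $y^*$ is almost constant on the expanders formed by a sample of these pairs, and we can give those expanders a smaller radius. We keep two covers, so that one can be rebuilt in this way while the other is in use.

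### 3.3 Sampling

We replace the smoothed objective by a Poisson sample of small hinge functions. A hinge is zero on one side of its breakpoint, so it can stay unread until its pair approaches the breakpoint.

The minimizer could exploit the sample by moving exactly the ends of the sampled hinges. We prevent this by applying to every vertex a random force that is much stronger than a single hinge. The distribution of the minimizer then barely depends on any one hinge.

## 4 Path Following

### 4.1 Meta-algorithm

**Definition 4.1** (Cover)**.** A *layer* $P$ is a partition of $V$ together with a *radius* $\rho_P\in(0,1]$ and a *budget* $B_P\ge n\rho_P$. It is *valid at $y$* if
$$\|y^*\|_P\le B_P\quad\text{and}\quad\|y\|_P\le Z^2B_P.$$
A *cover* $\mathcal P$ is a list of at most $1+L^2$ layers in order of non-increasing radius, whose first layer is the partition $\{V\}$ with budget $n$. It is valid if all its layers are. The *trivial cover* has only this first layer, with radius 1.

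A pair is *owned* by the last layer in which its two ends share a cluster. Let $E_P$ be the set of pairs owned by $P$. A pair $e\in E_P$ is *near* at $y$ if $|z_e(y)|\le\rho_P$. Define
$$\mathrm{Near}(y,\mathcal P)=\sum_{P\in\mathcal P}\ \sum_{e\in E_P\text{ near}}w_e\rho_P,\qquad \mathrm{Sep}(y,\mathcal P)=\sum_{e\text{ near},\ z_e(y^*)\ne0}w_e .$$

We write $r_P=\rho_P/Z^4$. To *shrink* a cover means to replace every radius $\rho_P$ by $r_P$. The algorithm alternates between two procedures, which we analyze in Sections 4.2 and 4.3.

**Lemma 4.2** (Step)**.** *Let $1\le\Gamma\le M$ and $y\in\mathcal X$. Let $\mathcal P_1,\mathcal P_2$ be covers that are valid at $y$ and whose layers satisfy $r_P\ge n^{-O(1)}$ and $B_P\le Tr_P$. Let $\alpha_1+\alpha_2=1$ with $0<\alpha_2\le 1/2$. Suppose that*
$$f(y)-\mathrm{OPT}\le\Gamma,\qquad \mathrm{Inv}(y)\le\Gamma,\qquad \alpha_j\mathrm{Near}(y,\mathcal P_j)\le\Gamma\quad(j=1,2).$$
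*Then, with probability $1-\tilde O(1/Z)$,* Step *returns $y'\in\mathcal X$ such that the shrunken covers $\mathcal P'_1,\mathcal P'_2$ are valid at $y'$ and*
$$f(y')-\mathrm{OPT}\le\tfrac\Gamma2,\qquad \mathrm{Inv}(y')\le\tfrac\Gamma2,\qquad \alpha_j\mathrm{Near}(y',\mathcal P'_j)\le\tfrac\Gamma4,\qquad \alpha_j\mathrm{Sep}(y',\mathcal P'_j)\le\tfrac\Gamma4 .$$

**Lemma 4.3** (Refine)**.** *Let $\mathcal P$ be valid at $y$, with $\mathrm{Near}(y,\mathcal P)\le U$ and $\mathrm{Sep}(y,\mathcal P)\le U$. For each distinct radius $\rho$ of $\mathcal P$,* Refine$(y,\mathcal P,U)$ *adds one layer of radius $\rho/R$ and budget $ZnR^2\rho$. With probability $1-\tilde O(1/Z)$, the new layers are valid at $y$ and the resulting list $\mathcal P^+$ satisfies $\mathrm{Near}(y,\mathcal P^+)\le U/\sqrt R$.*

> **Algorithm 1: Path following meta-algorithm**
>
> 1. Set $y\leftarrow\mathbf 1_{\{s\}}$ and $\Gamma\leftarrow M$. Let $\mathcal P_1$ be the trivial cover.
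> 2. Let $\mathcal P_2$ be the trivial cover, and set $\alpha\leftarrow1/(2M)$.
> 3. Repeat $L$ times:
>    - (a) Update $y$ by Step with $\alpha_2=\alpha$. Shrink both covers and halve $\Gamma$.
>    - (b) If $\Gamma<1$, return the best threshold cut of $y$ that separates $s$ from $t$.
>    - (c) Set $\mathcal P_2\leftarrow\text{Refine}(y,\mathcal P_2,\Gamma/\alpha)$ and $\alpha\leftarrow\min(1/2,\alpha\sqrt R)$.
> 4. Set $\mathcal P_1\leftarrow\mathcal P_2$ and go to line 2.

**Lemma 4.4.** *Algorithm 1 makes $O(\log n)$ calls to* Step *and* Refine*, and returns a minimum cut with probability $1-o(1)$.*

*Proof.* The number of calls is clear, since $\Gamma$ halves after each step.

We next check the conditions on the layers. After $i$ refinements, the radii of a cover are $1,R^{-1},\dots,R^{-i}$ times a common factor. So there are at most $1+L^2$ layers. A layer is created with $B_P/\rho_P\le ZnR^3$, and a cover takes part in at most $2L$ steps. Hence $B_P\le Tr_P$ and $r_P\ge R^{-L}Z^{-8L}\ge n^{-O(1)}$ in every step.

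Assume that no call fails. We show by induction that the other hypotheses of Lemma 4.2 hold at each step, together with $\mathrm{Near}(y,\mathcal P_1)\le\Gamma$.

- They hold initially, because $\sum_ew_e\le M$.
- After line 2, the trivial cover is valid because the first layer of $\mathcal P_1$ is valid. Also $\alpha\,\mathrm{Near}(y,\mathcal P_2)\le1/2\le\Gamma$.
- Line 3(a) preserves the bounds on $f$, $\mathrm{Inv}$ and $\mathrm{Near}(y,\mathcal P_1)$ for the halved $\Gamma$, since $\alpha_1\ge1/2$. It also establishes the hypothesis of Lemma 4.3 with $U=\Gamma/\alpha$.
- Line 3(c) gives $\mathrm{Near}(y,\mathcal P_2)\le\Gamma/(\alpha\sqrt R)$, which justifies the increase of $\alpha$.
- In the $L$-th repetition we have $\alpha=1/2$, because $R^{(L-1)/2}\ge M$. So $\mathrm{Near}(y,\mathcal P_2)\le\Gamma$ at line 4.

At termination $f(y)<\mathrm{OPT}+1$, so the returned cut is minimum. The total failure probability is $\tilde O(1/Z)$. ∎

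### 4.2 Sampled Step

Throughout this subsection we assume the hypotheses of Lemma 4.2. The index $P$ ranges over the layers of both covers, and $\alpha_P$ is the weight $\alpha_j$ of the cover containing $P$. Thus $\sum_{P:e\in E_P}\alpha_P=1$ for every pair $e$. Set
$$\lambda=\frac1{Z^2},\qquad \Lambda_P=\frac{\Gamma r_P}{Z^2B_P},\qquad b=\frac{\Gamma}{Z^3T},\qquad \theta=\frac{\lambda b}4,\qquad \sigma=\frac{\Gamma}{Z^4T^2}.$$
Note that $Zb\le\Lambda_P\le\lambda\Gamma/n$.

**Hinges.** Let $\chi(\tau)=\max_{0\le\nu\le1}(\nu\tau-\nu^2/2)$. This function equals $0$ for $\tau\le0$, equals $\tau^2/2$ on $[0,1]$, and equals $\tau-1/2$ for $\tau\ge1$. For integers $i\le3$ let $p_i=\frac18(\frac78)^{3-i}$. This is a probability distribution with mean $-4$. The average $\bar\chi(\tau)=\sum_ip_i\chi(\tau-i)$ satisfies
$$\tau_++\mathbf 1_{\tau\ge-2}\ \le\ \bar\chi(\tau)\ \le\ \tau_++O(1),\qquad \bar\chi(\tau)=O\big((7/8)^{|\tau|}\big)\ \text{ for }\tau\le0.\tag{3}$$
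The lower bound follows from Jensen's inequality $\bar\chi(\tau)\ge\chi(\tau+4)$. The upper bounds follow from $\chi(\tau-i)\le(\tau-i)_+$.

For each $P$, each $e\in E_P$ and each $i\le3$, draw an independent Poisson variable $\xi_{P,e,i}$ with mean
$$(1+\lambda)\,\alpha_Pw_er_Pp_i/\theta.\tag{4}$$
It is the number of copies of the *hinge* $\theta\chi(z_e(x)/r_P-i)$. We call $z_e(x)/r_P-i$ the *argument* of this hinge.

**Centers.** Give every cluster $C$ of every layer $P$ a new variable $x_{P,C}$. The *displacement* of $v\in C$ is
$$h_{P,v}(x)=(x_v-x_{P,C})/r_P.$$
A given point $x\in\mathcal X$ is extended to these variables by taking medians, so that $\sum_v|h_{P,v}(x)|=\|x\|_P/r_P$. Let $H(h)=\chi(h)+\chi(-h)$, which lies between $|h|-1/2$ and $|h|$. Draw independent variables $\beta_{P,v}$ with density proportional to $e^{-|\beta|/b}$.

**The objective.** For $\gamma\in\{1/2,1\}$ define
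$$\Phi_\gamma(x)=\langle g,x\rangle+\sum_{P,e,i}\xi_{P,e,i}\,\theta\chi\Big(\frac{z_e(x)}{r_P}-i\Big)+\sum_{P,v}\Big(\gamma\Lambda_PH(h_{P,v})+\beta_{P,v}h_{P,v}+\frac\sigma2h_{P,v}^2\Big),$$
with $x_s=1$ and $x_t=0$ fixed. The displacements determine $x$, so $\Phi_\gamma$ is strongly convex. Let $\hat x_\gamma$ be its minimizer, and write $\Phi=\Phi_1$ and $\hat x=\hat x_1$. The function $\Phi_{1/2}$ is used only in the analysis.

The procedure Step returns a point $y'\in\mathcal X$ whose coordinates are within
$$\zeta=\min\{1/(8M),\ \min_Pr_P/2\}$$
of those of $\hat x$. Theorem 6.1 shows how to compute such a point.

We first show that the minimizer cannot avoid the sampled hinges.

**Lemma 4.5** (No overfitting)**.** *For each $\gamma$, each index $(P,e,i)$, and each fixed measurable $\psi\ge0$,*
$$\mathbb E[\theta\,\xi_{P,e,i}\,\psi(\hat x_\gamma)]\ \ge\ \alpha_Pw_er_Pp_i\,\mathbb E[\psi(\hat x_\gamma)].$$

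*Proof.* Fix all the counts $\xi$. Up to an additive constant we can write $\Phi_\gamma(x)=\Psi(x)+\langle\vec\beta,x\rangle$, where $\vec\beta=\sum\beta_{P,v}\nabla h_{P,v}$ and $\Psi$ does not depend on $\beta$. The vectors $\nabla h_{P,v}$ span the space of free variables. So $\vec\beta$ has a positive log-concave density $\pi$, which is therefore continuous.

Let $e=\{u,v\}$ with $u\prec v$, and let $a=\nabla z_e/r_P=\nabla h_{P,u}-\nabla h_{P,v}$. We can shift $\vec\beta$ by $\tau a$ by shifting $\beta_{P,u}$ by $\tau$ and $\beta_{P,v}$ by $-\tau$. For $|\tau|\le\theta$, such a shift therefore changes $\pi$ by a factor of at most $e^{2\theta/b}\le1+\lambda$.

The map $x\mapsto-\nabla\Psi(x)$ is a piecewise affine bijection. Hence $\hat x_\gamma$ has density
$$\pi(-\nabla\Psi(x))\,\det\nabla^2\Psi(x)$$
almost everywhere. Now increase $\xi_{P,e,i}$ by one. This adds $\tau a$ to $\nabla\Psi(x)$ for some $\tau\in[0,\theta]$, and it adds a positive semidefinite matrix to the Hessian. So the new density is at least the old one divided by $1+\lambda$. The lemma follows from (4) and the identity $\mathbb E[X\psi(X)]=\mu\,\mathbb E[\psi(X+1)]$. ∎

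We compare the minimizer with the point $x^\circ=(1-\lambda)y^*+\lambda y$.

**Lemma 4.6** (Upper bounds)**.** *We have $\mathbb E\,\Phi(x^\circ)\le\mathrm{OPT}+\tilde O(\lambda\Gamma)$ and $\mathbb E\,\Phi(y)\le\mathrm{OPT}+\tilde O(\Gamma)$.*

*Proof.* At a fixed point $x$, the hinges of $(P,e)$ have expected value $(1+\lambda)\alpha_Pw_er_P\bar\chi(z_e(x)/r_P)$. For $x=x^\circ$, we use (3) to bound the excess of this value over $\alpha_Pw_ez_e(x)_+$.

- If $z_e(y^*)=0$ and $e$ is near at $y$, then $z_e(x^\circ)\le0$ and the excess is $O(\alpha_Pw_er_P)$. These terms sum to $O(\Gamma/Z^4)$.
- If $z_e(y^*)=0$ and $e$ is not near, or if $z_e(y^*)=-1$, then $z_e(x^\circ)/r_P\le-Z^2$. The excess is negligible.
- If $z_e(y^*)=1$, then $e$ is inverted and $z_e(x^\circ)\le1$. The excess is $O(\lambda\alpha_Pw_e)$, and these terms sum to $O(\lambda\Gamma)$.

By (1) and convexity, the first two parts of $\Phi(x^\circ)$ have expectation at most $f(x^\circ)+O(\lambda\Gamma)\le\mathrm{OPT}+O(\lambda\Gamma)$. Validity gives $\|x^\circ\|_P\le2B_P$. So each layer adds at most $2\lambda\Gamma+2\sigma T^2=O(\lambda\Gamma)$ in expectation.

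At $y$, the near pairs contribute $O(\Gamma/Z^4)$ and the other pairs a negligible amount. Also $\langle g,y\rangle=f(y)$. Since $\|y\|_P\le Z^2B_P$, each layer adds $O(\Gamma)$. ∎

**Lemma 4.7** (Lower bound)**.** *For $\gamma\in\{1/2,1\}$,*
$$\mathbb E\min\Phi_\gamma\ \ge\ \mathbb E\Big[f(\hat x_\gamma)+\sum_{P}\ \sum_{e\in E_P:\ |z_e(\hat x_\gamma)|\le2r_P}\alpha_Pw_er_P\Big]-\tilde O(\lambda\Gamma).$$
*In particular, $\mathbb E\min\Phi_\gamma\ge\mathrm{OPT}-\tilde O(\lambda\Gamma)$.*

*Proof.* Strong convexity makes $\hat x_\gamma$ integrable. Apply Lemma 4.5 with $\psi(x)=\chi(z_e(x)/r_P-i)$ and sum over all indices. By (3) and (1), the first two parts of $\Phi_\gamma(\hat x_\gamma)$ have at least the stated expectation.

Each summand of the third part is at least $-\Lambda_P/2-(|\beta_{P,v}|-\Lambda_P/2)_+^2/(2\sigma)$. The first of these two terms sums to $-\tilde O(\lambda\Gamma)$. The second has negligible expectation, because $\Lambda_P\ge Zb$. ∎

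Call $(P,e)$, with $e\in E_P$, *undecided* if $z_e(y^*)\ne0$ and $z_e(y^*)\,z_e(\hat x)\le2r_P$.

**Lemma 4.8** (Few undecided pairs)**.** *We have $\mathbb E\sum_{(P,e)\text{ undecided}}\alpha_Pw_e=\tilde O(\lambda\Gamma)$.*

*Proof.* Since $\nabla\Phi(\hat x)=0$, the difference $\Phi(x^\circ)-\Phi(\hat x)$ is the sum of the Bregman divergences of the terms of $\Phi$. All of these are nonnegative. A hinge with argument $\hat\tau$ at $\hat x$ and argument $\tau^\circ$ at $x^\circ$ contributes
$$\theta\big(\chi(\tau^\circ)-\chi(\hat\tau)-\chi'(\hat\tau)(\tau^\circ-\hat\tau)\big).$$

By Lemma 2.1, the pairs with $z_e(y^*)=1$ and $|z_e(y)|>1/(4\lambda)$ have total weight at most $4\lambda\Gamma$. We discard them. Consider any other undecided $(P,e)$.

- If $z_e(y^*)=-1$, take $i=-3$. Then $\hat\tau\ge1$ and $\tau^\circ\le3-(1-\lambda)/r_P$. Each copy of this hinge contributes $\theta(1/2-\tau^\circ)\ge\theta/(2r_P)$.
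- If $z_e(y^*)=1$, take $i=2$. Then $\hat\tau\le0$ and $\tau^\circ\ge(3/4-\lambda)/r_P-2$. Each copy contributes $\theta\chi(\tau^\circ)\ge\theta/(2r_P)$.

Apply Lemma 4.5 with $\psi$ the indicator of being undecided. Summing over the pairs that were not discarded,
$$\mathbb E[\Phi(x^\circ)-\Phi(\hat x)]\ \ge\ \frac{p_{-3}}2\sum_{P,e}\alpha_Pw_e\Pr[(P,e)\text{ is undecided}].$$
The left side is $\tilde O(\lambda\Gamma)$ by Lemmas 4.6 and 4.7. ∎

Section 6 needs the following facts about the starting point.

**Lemma 4.9** (Good start)**.** *With probability $1-\tilde O(1/Z)$, we have $\Phi(y)\le\min\Phi_{1/2}+Z\Gamma$, and at most $Z^2T$ hinges have a positive argument at $y$.*

*Proof.* The variable $\Phi(y)-\min\Phi_{1/2}$ is nonnegative, and its mean is $\tilde O(\Gamma)$ by Lemmas 4.6 and 4.7. The expected number of hinges on near pairs is $O(\Gamma/(Z^4\theta))=O(ZT)$. On any other pair a positive argument requires $i<-Z^4$, and the expected number of such hinges is negligible. Apply Markov's inequality to both variables. ∎

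*Proof of Lemma 4.2.* We have
$$\tfrac12\sum_{P,v}\Lambda_PH(h_{P,v}(\hat x))=\Phi(\hat x)-\Phi_{1/2}(\hat x)\le\Phi(x^\circ)-\min\Phi_{1/2}.$$
Together with Lemmas 4.6–4.8, this shows that each of the four nonnegative quantities
$$f(\hat x)-\mathrm{OPT},\qquad \sum_{|z_e(\hat x)|\le2r_P}\alpha_Pw_er_P,\qquad \sum_{\text{undecided}}\alpha_Pw_e,\qquad \sum_{P,v}\Lambda_PH(h_{P,v}(\hat x))$$
has expectation $\tilde O(\Gamma/Z^2)$. With probability $1-\tilde O(1/Z)$, all four are at most $\Gamma/Z$ and the computation of Theorem 6.1 succeeds.

Passing from $\hat x$ to $y'$ changes $f$ by at most $1/4$, and it changes each $z_e$ by at most $\min_Pr_P$. So the first two quantities give the bounds on $f(y')$ and on $\mathrm{Near}$. Every pair counted by $\mathrm{Inv}(y')$ or by $\mathrm{Sep}(y',\mathcal P'_j)$ is undecided, so the third gives the bounds on $\mathrm{Inv}$ and $\mathrm{Sep}$. The fourth gives
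$$\|y'\|_P\le r_P\Big(\frac{\Gamma}{Z\Lambda_P}+\frac n2\Big)+n\zeta\le ZB_P+nr_P\le Z^2B_P.$$
Shrinking does not change partitions or budgets, so the covers remain valid. ∎

### 4.3 Refining a Cover

For each radius $\rho$ of $\mathcal P$, the procedure Refine samples a multigraph $H_\rho$. Every near pair whose owner has radius $\rho$ receives an independent Poisson number of copies, with mean
$$w_e\rho\,nR/U.\tag{5}$$
The partition of the new layer $Q_\rho$ is obtained by applying Lemma 2.2 to $H_\rho$ with $\phi=1/R$.

*Proof of Lemma 4.3.* In expectation, $H_\rho$ has at most $nR$ edges, and at most $\rho nR$ of them are separated by $S^*$. With probability $1-\tilde O(1/Z)$, none of these counts exceeds its bound by more than a factor $Z$. Every edge of $H_\rho$ has $|z_e(y)|\le\rho$. Lemma 2.2 then bounds both $\|y^*\|_{Q_\rho}$ and $\|y\|_{Q_\rho}$ by $R\cdot Z\rho nR$, which is the budget.

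There are $\tilde O(Zn)$ edges of $H_\rho$ between clusters of $Q_\rho$. Apply (2), with $\tau=2n\ln n$, to the number of edges between clusters for each of the at most $n^n$ partitions of $V$. It follows that w.h.p. the means (5) of the pairs between clusters of $Q_\rho$ also sum to $\tilde O(Zn)$. So these pairs have $\sum w_e\rho=\tilde O(ZU/R)$.

Adding layers never increases the radius assigned to a pair. Hence every pair that is near in $\mathcal P^+$ was near in $\mathcal P$, say with radius $\rho$. Either it lies between clusters of $Q_\rho$, or its new radius is at most $\rho/R$. Therefore
$$\mathrm{Near}(y,\mathcal P^+)\le\tilde O(ZU/R)+U/R\le U/\sqrt R.\qquad∎$$

## 5 Heavy Hitters

This section describes how one instance accesses a matrix $A^0$ that is shared by all instances. The instance can read single entries of $A^0$. It can also make a *request*, which returns $A^0\mathbf 1_X$ for a set $X\subseteq V$ of its choice. Section 7 answers the requests in batches.

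**Lemma 5.1** (HeavyHitter)**.** *Let $A^0$ be an $n\times n$ matrix of nonnegative, polynomially bounded integers with zero diagonal, and let $q\ge\sqrt n$. There is a deterministic data structure with the following operations.*

- Initialize: *Takes an order $\prec$, a cover, and polynomially bounded integer labels $\ell_{P,v}$ for each layer $P$ and vertex $v$. It implicitly sets $A=A^0$.*
- Relabel$(P,v,\ell)$: *Sets $\ell_{P,v}\leftarrow\ell$.*
- SetEntry$(v,u,a)$: *Sets $A_{vu}\leftarrow a$, where $u\neq v$ and $a\ge0$.*
- Sum$(P,v,I,J)$: *Returns the sum of $A_{vu}$ over all $u$ such that $\{u,v\}\in E_P$, the rank of $u$ lies in the interval $I$, and $\ell_{P,u}$ lies in the interval $J$.*
- Report$(P,v,I,J)$: *Lists the nonzero terms of this sum.*

*Initialization and $n^{1+o(1)}$ further operations, reporting $n^{1+o(1)}$ terms in total, take $n^{1+o(1)}q$ time and $n^{1+o(1)}/q$ requests.*

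*Proof.* We reduce all operations to sums over a family of changing sets, and then maintain these sums.

**The sets.** A set of the family is specified by a layer $P$, a subset of the layers, one cluster from each layer in this subset, a dyadic interval of ranks, and a dyadic interval of labels. It consists of the vertices that lie in all the chosen clusters and whose rank and label $\ell_{P,\cdot}$ lie in the chosen intervals. We store a set only once it becomes nonempty.

Each vertex belongs to $\tilde O(2^{L^2})=n^{o(1)}$ sets. So Initialize causes $n^{1+o(1)}$ insertions into sets, and Relabel causes $n^{o(1)}$ insertions and deletions.

**Sum and Report.** Write $u\sim_Pv$ if $u$ and $v$ share a cluster of $P$. The indicator of $\{u,v\}\in E_P$ is
$$\mathbf 1_{u\sim_Pv}\prod_{Q\text{ after }P}(1-\mathbf 1_{u\sim_Qv}).$$
Expand this product, and split $I$ and $J$ into dyadic intervals. This expresses Sum as a signed combination of $n^{o(1)}$ values $(A\mathbf 1_X)_v$ for sets $X$ of the family. Since $A\ge0$, Report can bisect $I$ and discard the intervals whose sum is zero. This takes one call to Sum, plus $O(\log n)$ calls per reported term.

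**Maintaining the sums.** For each set $X$ we keep a snapshot $X^\circ$, initially empty, and the list of changes since the snapshot was taken. If the snapshot is nonempty, we also store the vector $A\mathbf 1_{X^\circ}$.

When the list reaches length $q$, we take a new snapshot. We request $A^0\mathbf 1_X$ and add $(A-A^0)\mathbf 1_X$, which takes $n^{1+o(1)}$ time. There are $n^{1+o(1)}/q$ snapshots in total, and they cost $n^{2+o(1)}/q\le n^{1+o(1)}q$ time.

A value $(A\mathbf 1_X)_v$ is obtained from the stored vector and the list in $\tilde O(q)$ time. SetEntry corrects at most one entry of each stored vector, which takes $n^{1+o(1)}/q\le n^{o(1)}q$ time. ∎

## 6 Dual Solution Maintenance

We now minimize $\Phi$ while reading only a small part of the sample. For each layer $P$ and each $i$, let $A^{P,i}$ be a symmetric matrix with an independent Poisson entry of mean (4) for *every* pair $e$. The counts $\xi_{P,e,i}$ are its entries on $E_P$. With high probability all entries and all $\beta_{P,v}$ are polynomially bounded, and all matrices with $i<-Z$ are zero. We assume this, and keep one HeavyHitter for each of the $n^{o(1)}$ remaining matrices.

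**Theorem 6.1.** *Assume the hypotheses of Lemma 4.2, and let $g$ be given. With probability $1-\tilde O(1/Z)$, Algorithm 2 finds the vertex coordinates of $\hat x$ to within $\zeta$. It uses $n^{1+o(1)}$* HeavyHitter *operations, which report $n^{1+o(1)}$ terms, and $n^{1+o(1)}$ additional time.*

### 6.1 Barrier

Apart from an affine function, $\Phi$ is a sum of *terms* $\varphi_a(\tau_a(x))$. Each argument has the form $\tau_a(x)=(x_v-x_{v'})/r_a+\text{const}$, where $v$ and $v'$ are vertices or centers. Each $\varphi_a$ is either $\sigma\tau^2/2$, or $\vartheta\chi(\tau)$ with $\vartheta\in\{\theta,\Lambda_P\}$.

For $\delta>0$ we leave the quadratic terms unchanged, and replace $\vartheta\chi$ by
$$\varphi^\delta(\tau)=\max_{0<\nu<1}\Big(\vartheta(\nu\tau-\nu^2/2)+\delta\ln\big(\nu(1-\nu)\big)\Big).$$
The *capacity* of a term is $u(\tau)=\sqrt{\delta\,(\varphi^\delta)''(\tau)}$.

**Lemma 6.2.** *Let $\delta\ge n^{-O(1)}$ and $\kappa\le1/32$. Every term has the following properties.*

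1. *$\varphi^\delta\le\varphi$, and $\varphi^\delta(\tau)\ge\varphi(\tau)-\tilde O(\delta)$ for $|\tau|\le n^{O(1)}$.*
2. *$\varphi^\delta(\tau+\Delta)\ge\varphi^\delta(\tau)+(\varphi^\delta)'(\tau)\Delta+u(\tau)|\Delta|/2-\delta$.*
3. *If $u(\tau)|\Delta|\le2\kappa\delta$, then $u(\tau+\Delta)\in(1\pm3\kappa)u(\tau)$ and $|(\varphi^\delta)'(\tau+\Delta)-(\varphi^\delta)'(\tau)|\le4\kappa u(\tau)$.*
4. *If $\varphi=\theta\chi$, $\delta\le\theta/32$ and $\tau\in[1/4,3/4]$, then $u(\tau)\ge\sqrt{\delta\theta/2}$.*

*Proof.* The upper bound in item 1 is clear. For the lower bound, clamp the maximizer in the definition of $\chi$ to $[\varsigma,1-\varsigma]$, where $\varsigma=\min\{1/2,\ \delta/(\vartheta(1+|\tau|))\}$. This loses at most $\delta$, and the logarithm contributes at least $\delta\ln(\varsigma/2)$.

Next we show that $d(\tau)=\delta/u(\tau)$ is 1-Lipschitz. For a quadratic term it is constant. Otherwise let $\psi(\nu)=\vartheta\nu^2/2-\delta\ln(\nu(1-\nu))$. The maximizer satisfies $\psi'(\nu)=\vartheta\tau$. Hence $(\varphi^\delta)''=\vartheta^2/\psi''(\nu)$ and
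$$d'(\tau)=\frac{\sqrt\delta\,\psi'''(\nu)}{2\psi''(\nu)^{3/2}}.$$
With $\nu_0=\min(\nu,1-\nu)$ we have $|\psi'''|\le2\delta/\nu_0^3$ and $\psi''\ge\delta/\nu_0^2$. So $|d'|\le1$.

Since $(\varphi^\delta)''=\delta/d^2$, item 3 follows directly. Integrating twice shows that the Bregman divergence from $\tau$ to $\tau+\Delta$ is at least $\delta(\varrho-\ln(1+\varrho))$, where $\varrho=|\Delta|/d(\tau)$. This is at least $\delta(\varrho/2-1)$, which gives item 2.

For item 4, we have $\psi'(1/4)<\theta/4$ and $\psi'(3/4)>3\theta/4$. So $\nu\in[1/4,3/4]$ and $\psi''(\nu)\le\theta+32\delta\le2\theta$. ∎

### 6.2 Algorithm

Set
$$D=Z^4T,\qquad N=K^{10}T,\qquad \kappa=\frac1{32K},\qquad \delta_0=\frac{Z\Gamma}N.$$
Then $\delta_0/\theta=4Z^6T/N\le1/32$.

**Labels.** We keep integer labels with $|h_{P,v}(x)-\ell_{P,v}|\le1$. Consider a hinge $(P,e,i)$, where $e=\{u,v\}$ and $u\prec v$. It is *revealed*, permanently, once
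$$\ell_{P,u}-\ell_{P,v}\ge i-3.$$
An unrevealed hinge has argument at most $-2$, so it is zero at the current point.

Whenever a label $\ell_{P,v}$ is set, we find the newly revealed hinges with two calls to Report for each $i$. One call covers the vertices before $v$ and the other covers those after $v$. We then set the reported entries and their transposes to zero, so that they are not reported again.

Let $\Phi^\delta$ be $\Phi$ with the unrevealed hinges removed and every remaining term replaced by $\varphi^\delta$.

**The auxiliary graph.** We apply Lemma 2.3 to a graph whose nodes are the free variables and one ground node, which stands for both $s$ and $t$. Its potentials, taken relative to the ground node, record the change in $x$. The gradient at the ground node is chosen to make the sum zero. There are two kinds of edges.

- Every nonconstant term $a$ of $\Phi^\delta$ is an edge of capacity $\bar u_a/r_a$. Here $\bar u_a$ is the capacity of the term when it was last *refreshed*. The gradient $\bar g$ uses the derivative of the term at that same moment.
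- Every displacement $h_{P,v}$ has a *detector* edge $a$ from $v$ to its center. It has $\tau_a=h_{P,v}$, the fixed value $\bar u_a=N\delta/D$, and capacity $\bar u_a/r_P$. It does not contribute to the gradient.

The detectors make the graph connected.

> **Algorithm 2: Minimizing the sampled function**
>
> 1. Set $x\leftarrow y$. Set each label to the integer nearest its displacement, and reveal hinges.
> 2. For $\delta=\delta_0,\delta_0/2,\dots$, down to a sufficiently small inverse polynomial, run the following *stage*.
>    - (a) Initialize Lemma 2.3 with $\eta=\kappa\delta$, and process every edge as in (c).
>    - (b) If the returned ratio exceeds $-1/(4K)$, end the stage. Otherwise call Toggle.
>    - (c) Refresh every reported term. For every reported detector with $|h_{P,v}-\ell_{P,v}|\ge3/4$, reset the label to the nearest integer and insert the newly revealed hinges. Go to (b).
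> 3. Return the vertex coordinates of $x$.

### 6.3 Proof of Theorem 6.1

Assume the event of Lemma 4.9. We analyze the run for as long as $\Phi^\delta$ has at most $N$ terms. At the end we show that w.h.p. this limit is never exceeded.

**Approximations.** Each toggle has $\sum_a\bar u_a|\Delta\tau_a|\le\kappa\delta$. So at all times, including along a toggle, $\bar u_a\tau_a$ is within $2\kappa\delta$ of its value at the last refresh or report. Item 3 of Lemma 6.2 therefore applies to every term.

A displacement moves by at most $2\kappa D/N<1/4$ between two checks. Hence the labels stay within distance 1, as required.

**Monotonicity.** A toggle $\Delta$ has $\langle\bar g,\Delta\rangle\le-\kappa\delta/(4K)$. The error from outdated derivatives is at most $4\kappa\cdot\kappa\delta$. So each toggle decreases $\Phi^\delta$ by at least $\kappa\delta/(8K)$. Revealing a hinge after a toggle does not increase $\Phi^\delta$, because $\varphi^\delta\le\varphi=0$ at that moment.

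**Boundedness.** As long as the displacements are polynomially bounded, item 1 gives
$$\Phi(x)-\tilde O(N\delta)\le\Phi^\delta(x)\le\Phi(x)\tag{6}$$
at the current point. Summing over the stages, every iterate has $\Phi(x)\le\Phi(y)+\tilde O(Z\Gamma)$. By Lemma 4.9,
$$\tfrac12\sum_{P,v}\Lambda_PH(h_{P,v}(x))=\Phi(x)-\Phi_{1/2}(x)\le\tilde O(Z\Gamma).$$
Since $\Lambda_P\ge\Gamma/(Z^2T)$, this implies
$$\sum_{P,v}|h_{P,v}(x)|\le D/2.\tag{7}$$
One toggle changes a displacement by less than 1, so (6) and (7) hold throughout by induction. The bound (7) also holds at $\hat x$, because $\Phi(\hat x)\le\Phi(y)$. All capacities stay between $n^{-O(1)}$ and $n^{O(1)}$, since $d$ is 1-Lipschitz and $(\varphi^\delta)''\le\max(\vartheta,\sigma)$.

**Correctness.** When a stage ends, Lemma 2.3 gives $\langle\bar g,\Delta\rangle\ge-\frac14\sum_a\bar u_a|\Delta\tau_a|$ for every direction $\Delta$. Take $\Delta=\hat x-x$. By (7), the detectors contribute at most $N\delta$ to this sum. Item 3 then yields
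$$\langle\nabla\Phi^\delta(x),\Delta\rangle\ge-\tfrac12\sum_{\text{terms }a}u_a(\tau_a(x))\,|\Delta\tau_a|-N\delta .$$
Summing item 2 over the terms gives $\Phi^\delta(\hat x)\ge\Phi^\delta(x)-2N\delta$. Since $\Phi^\delta(\hat x)\le\Phi(\hat x)$, it follows from (6) that
$$\Phi(x)\le\Phi(\hat x)+\tilde O(N\delta).\tag{8}$$
The function $\Phi$ is $\sigma$-strongly convex in the displacements. For a first layer $P$ we have $x_v=r_P(h_{P,v}-h_{P,t})$. So $O(\log n)$ stages suffice for accuracy $\zeta$.

**Number of toggles and label changes.** The bound (8) also holds when a stage begins. For the first stage this is Lemma 4.9, and for later stages it follows from the previous stage. By (6), a stage can decrease $\Phi^\delta$ by only $\tilde O(N\delta)$. It therefore has $\tilde O(NK^2)$ toggles, and
$$\sum_{\text{toggles}}\ \sum_a\bar u_a|\Delta\tau_a|\le\tilde O(KN\delta).\tag{9}$$
Restricting (9) to the detectors shows that the displacements travel a total distance of $\tilde O(KD)$. Each label change requires a distance of at least $1/4$. So the whole run has at most $Y=ZKD\le K^6T$ label changes. Note that $N$ cancels in this bound.

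**Number of revealed hinges.** Call a hinge $(P,e,i)$ *passed* if $\ell_{P,u}-\ell_{P,v}\ge i+3$ at some time. At that time its argument is at least 1. So either it is one of the at most $Z^2T$ hinges with a positive argument at $y$, or its argument has crossed the interval $[1/4,3/4]$ while it was revealed.

By item 4 and (9), the total distance that hinge arguments travel inside this interval during one stage is
$$\tilde O\big(KN\delta/\sqrt{\delta\theta}\big)\le\tilde O\big(KN\sqrt{\delta_0/\theta}\big)=\tilde O\big(KZ^3\sqrt{NT}\big)\le\tilde O(K^9T).$$
Hence at most $\tilde O(K^9T)$ hinges are passed.

It remains to compare revealed hinges with passed hinges. Fix any sequence of at most $Y$ label changes, without reference to the sample. Let $m_{P,e}$ be the largest value that $\ell_{P,u}-\ell_{P,v}$ takes along it. The revealed hinges are those with $i\le m_{P,e}+3$, and the passed ones are those with $i\le m_{P,e}-3$.

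Both counts are Poisson variables. Since $\sum_{i\le j}p_i=\min\{1,(7/8)^{3-j}\}$, the first mean is at most $(8/7)^6<3$ times the second. The initial labels do not depend on the sample, so there are $2^{O(Y\log n)}$ sequences to consider. By (2) and a union bound, w.h.p. every such sequence satisfies
$$\#\text{revealed}\le12\cdot\#\text{passed}+\tilde O(Y).$$

This applies in particular to the actual run, up to and including any label change that would bring the number of terms above $N$. At that point only $\tilde O(K^9T)<N/2$ hinges are revealed, and there are $\tilde O(n)$ other terms. So the limit $N$ is never exceeded.

**Complexity.** There are $\tilde O(NK^2)$ toggles and $\tilde O(NK^3)$ reported edges, and each costs $n^{o(1)}$ amortized time. There are $\tilde O(n)+Y$ label assignments, and each causes $O(Z)$ HeavyHitter operations. At most $N$ matrix entries are reported and set to zero. All of these quantities are $n^{1+o(1)}$. ∎

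## 7 All-Pairs Max-Flow Algorithms

### 7.1 Running the Instances Together

*Proof of Theorem 1.1.* We run Algorithm 1 on all $k$ instances.

**Shared matrices.** In each call to Step or Refine, the values of $\Gamma$ and $\alpha$ and the list of radii are the same for every instance. Hence the means (4) and (5) depend on the instance only through $w_e$.

Using the capacities of $G$, we draw in advance the matrices $A^{P,i}$ for every call to Step. We also draw one symmetric matrix with means (5) for every radius of every call to Refine. Together with the capacity matrix and its transpose, this gives $n^{o(1)}$ shared matrices, built in $n^{2+o(1)}$ time. Each instance uses SetEntry to overwrite the entries of its $O(n)$ modified pairs, drawing them afresh in the random matrices.

For a fixed instance, the entries used in a call are independent of all earlier calls and have the distribution required in Section 4. So Lemma 4.4 applies to each instance. We do not need independence between instances.

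**Cost of one instance.** An instance accesses the matrices in three ways.

- The vector $g$ of (1), which also gives the values of the threshold cuts, takes $2n$ calls to Sum with the trivial cover.
- Step is implemented by Theorem 6.1.
- In Refine, the condition $|y_u-y_v|\le\rho$ defines an interval of ranks for each $v$. So Report lists the multigraphs $H_\rho$. They have $\tilde O(ZnR)$ edges by the proof of Lemma 4.3, and Lemma 2.2 decomposes them in $n^{1+o(1)}$ time.

By Lemma 5.1, a successful run takes $n^{1+o(1)}q$ time and makes $n^{1+o(1)}/q$ requests. We abort any run that exceeds these limits or the polynomial bounds on its numbers.

**Answering the requests.** We proceed in rounds. In each round, every unfinished instance runs until its next request. For each shared matrix, we collect the requested indicator vectors as the columns of an $n\times k$ matrix and compute one product. There are $n^{1+o(1)}/q$ rounds, so the total time is
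$$n^{1+o(1)}\big(kq+\mathrm{MM}(n,k)/q\big).$$
We choose $q=\lceil\sqrt{\mathrm{MM}(n,k)/k}\,\rceil\ge\sqrt n$. This gives the stated bound, which also covers the construction of the shared matrices.

**Success probability.** Every run that is not aborted returns an $s$-$t$ cut with its exact value. Each run returns a minimum cut with probability $1-o(1)$. We repeat the whole computation $O(\log n)$ times and keep the best cut for each instance. A union bound over the instances completes the proof. ∎

### 7.2 Applications to Flows, Connectivity, and Matching

**Corollary 7.1.** *For graphs with $n$ vertices and polynomially bounded integer capacities, the following can be computed w.h.p. in $n^{2+\omega(1,1,2)/2+o(1)}$ time:*

- *all-pairs max-flow values and minimum cuts in a directed graph;*
- *all-pairs max-flow values in a directed or undirected graph with vertex capacities;*
- *the maximum matching sizes of any $n^2$ given induced subgraphs of a bipartite graph.*

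*The following can be computed w.h.p. in $n^{(3+\omega)/2+o(1)}$ time:*

- *the max-flow values from one source to all sinks, with edge or vertex capacities;*
- *for fixed $s$ and $t$, the max-flow value of $G-v$ for every other vertex $v$.*

*Proof.* Apply Theorem 1.1 with $k=O(n^2)$ or $k=O(n)$.

For vertex capacities, split every vertex $v$ into an arc $(v_{\rm in},v_{\rm out})$ with the capacity of $v$. Replace every arc $(u,v)$ by $(u_{\rm out},v_{\rm in})$ with capacity $nW$, using both directions for an undirected edge. Then ask for the flow from $s_{\rm out}$ to $t_{\rm in}$. For adjacent terminals the flow is unbounded. To count internally disjoint paths instead, give every arc capacity 1.

For matchings, direct all edges from left to right with capacity 1, and add two isolated vertices $s$ and $t$. Each instance adds unit arcs from $s$ to its left vertices and from its right vertices to $t$.

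Finally, the failure of a vertex sets at most $2n$ capacities to zero. ∎
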